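\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Non-existence of Singular Real Polarizations]{Non-existence of Real Polarizations with Non-degenerate Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Geometric quantization in a real polarization starts from a fibration of the phase space by Lagrangian tori. On most closed symplectic manifolds such a fibration must have singular fibres. The standard assumption is that its singularities are non-degenerate, i.e. products of elliptic, hyperbolic and focus-focus ones.

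We prove that such polarizations need not exist. In dimension at least four there is none on a closed symplectic manifold which admits a metric of negative curvature, on an irreducible compact quotient of the polydisc, or on a generic linear symplectic torus. In particular, every completely integrable system on these manifolds has a degenerate singular point.

No stability or non-splitting condition is imposed on the singular fibres. We replace the decomposition of a singular fibre into a product, which requires such a condition, by a study of random rhombic tilings in its universal cover.
\end{abstract}

\maketitle

\section{Introduction}
\label{Section 1}
To quantize a closed symplectic manifold $(X,\omega)$ geometrically, one has to choose a polarization. A K\"ahler polarization gives the Hilbert spaces $H^0(X,L^{\otimes k})$, on which deformation quantization acts through Toeplitz operators. A real polarization with compact leaves gives Hilbert spaces with bases labelled by the Bohr-Sommerfeld leaves. Leung and Yau \cite{LY} showed that deformation quantization acts on these spaces too when $X$ is a torus with two transversal real polarizations, and Yamashita \cite{Y} constructed such an action for Lagrangian torus bundles.

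Few closed manifolds are Lagrangian torus bundles, so a general theory must allow singular leaves. The usual class consists of the \emph{non-degenerate} singularities, which play the role of Morse singularities for integrable systems (see Definition \ref{Definition 2.1}). Quantization in such polarizations is developed in \cite{H, HM, MPS}, among other works. All these constructions presuppose a polarization, and their scope depends on the following question.
\begin{quote}
\emph{Does every closed symplectic manifold have a real polarization with compact leaves and non-degenerate singularities?}
\end{quote}
This is also the existence problem for integrable systems with non-degenerate singularities; see \cite{BF, Z2} for background.

Two extreme cases are understood. If singularities are unrestricted, then every symplectic manifold carries a smooth integrable system, obtained by packing it with Darboux balls \cite{F}. If hyperbolic singularities are forbidden, then the $4$-manifolds which occur form the short list of Leung and Symington \cite{LS}. Hyperbolic singularities enlarge this list greatly. Any Morse function polarizes a surface, so all products of surfaces occur, and neither general type nor positive simplicial volume is an obstruction. We know of no earlier obstruction for the full non-degenerate class. Our first main result answers the question in the negative.

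\begin{theorem}
\label{Theorem 1.1}
Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n\geq 4$. Suppose that either
\begin{enumerate}
\item $X$ admits a Riemannian metric of negative sectional curvature; or
\item $X$ is the quotient of the polydisc by a torsion-free irreducible lattice in $\operatorname{PSL}_2(\R)^n$, and $\omega$ is an invariant K\"ahler form.
\end{enumerate}
Then $X$ has no real polarization with compact leaves and non-degenerate singularities. In particular, every integrable system $F: X\to\R^n$ has a degenerate singular point.
\end{theorem}

Case (1) includes all compact quotients of the complex ball of dimension $n\geq2$. These are projective K\"ahler-Einstein manifolds, so they have Berezin-Toeplitz quantizations, but there is no real polarization in the above class to compare them with.

Our second main result concerns the manifolds studied in \cite{LY}. It shows that the answer can depend on the periods of $\omega$.

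\begin{theorem}
\label{Theorem 1.2}
Let $X=\R^{2n}/\Z^{2n}$, $n\geq2$, with a translation-invariant symplectic form $\omega$. If $X$ has a real polarization with compact leaves and non-degenerate singularities, then $\omega(u,v)=0$ for two linearly independent $u,v\in\Z^{2n}$.

Hence there is no such polarization for almost every $\omega$. For $n=2$, there is one if and only if there is a linear Lagrangian fibration.
\end{theorem}

Both theorems follow from a vanishing theorem, which is our third main result.

\begin{theorem}
\label{Theorem 1.3}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq4$, with a real polarization with compact leaves and non-degenerate singularities. Let $\Gamma$ be a torsion-free group, $\rho:\pi_1X\to\Gamma$ a homomorphism and $c\in H^4(\Gamma,\R)$. Assume one of the following.
\begin{enumerate}
\item[(a)] Every non-trivial element of $\Gamma$ lies in a unique maximal cyclic subgroup, and for every leaf $\Lambda$, any two commuting elements of $\pi_1\Lambda$ are sent into a common cyclic subgroup.
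\item[(b)] Every non-trivial element of $\Gamma$ has abelian centralizer, and $c$ is represented by a bounded cocycle.
\end{enumerate}
Then
\begin{equation}
\label{Equation 1.1}
\int_X\rho^*c\smile[\omega]^{n-2}=0 .
\end{equation}
\end{theorem}

The closest earlier work is Zung's decomposition theorem \cite{Z1}. It says that a non-degenerate singular leaf is finitely covered by a product of elementary ones, provided that it satisfies the \emph{non-splitting} (or topological stability) condition. Products are incompatible with negative curvature, as in the work of Kotschick and L\"oh \cite{KL} and of Monod and Shalom \cite{MS}, and this suggests Theorem \ref{Theorem 1.1}. There are two difficulties. First, non-degeneracy does not imply non-splitting, so a product structure is not available. Second, fundamental groups of singular leaves are usually not amenable, so Gromov's vanishing theorem \cite{G} does not apply.

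The proof accordingly has two stages. In the first stage we show that, on a leaf of corank at most two, $\rho$ either has small (cyclic or abelian) image or factors through a free group. The main case is a leaf with saddle-saddle points. In its universal cover we smooth the singular walls independently at random. Each smoothing is a union of planes tiled by rhombi, and a zero-one law recovers as much of a product structure as we need. In the second stage we use $[\omega]^{n-2}$ to restrict to a two-dimensional family of leaves. Over this family the factorizations can be made compatible, and then $\rho^*c$ vanishes because $2+1<4$.

The paper is organized as follows. Section \ref{Section 2} reviews non-degenerate singularities. Sections \ref{Section 3}, \ref{Section 4} and \ref{Section 5} carry out the first stage; they treat torus actions, random tilings and fundamental groups of leaves. The theorems are proved in Section \ref{Section 6}. Appendix \ref{Appendix A} extends them, in dimension four, to some degenerate singularities.

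\section{Review of Real Polarizations with Non-degenerate Singularities}
\label{Section 2}
This section fixes definitions and recalls the normal form theorem.

An \emph{integrable system} on a symplectic $2n$-manifold is a smooth map $F$ to $\R^n$ whose components Poisson commute and are independent on a dense set. If $F$ is proper over an open subset of $\R^n$, its components generate an action of $\R^n$, written $u\cdot x$. Let $x$ be a point where $dF$ has rank $r$, and call $n-r$ its \emph{corank}. The linear combinations of the components of $F$ which are critical at $x$ have Hessians on the symplectic space $\ker d_xF/T_x(\R^n\cdot x)$. The point is \emph{non-degenerate} if these Hessians span a Cartan subalgebra of $\mathfrak{sp}(2n-2r,\R)$.

\begin{definition}
\label{Definition 2.1}
A \emph{real polarization with compact leaves and non-degenerate singularities} on $X$ is a partition of $X$ into compact connected sets, called \emph{leaves}, with the following property. Every leaf has an open neighbourhood $U$ with a proper map $F$ from $U$ to an open subset of $\R^n$ such that
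\begin{enumerate}
\item $F$ is an integrable system all of whose points are non-degenerate;
\item the connected components of the fibres of $F$ are leaves.
\end{enumerate}
The \emph{corank} of a leaf is the largest corank of its points.
\end{definition}

This includes Lagrangian torus bundles, almost toric fibrations and globally defined non-degenerate integrable systems.

\begin{theorem}[Eliasson \cite{E}, Miranda-Zung \cite{MZ}]
\label{Theorem 2.2}
Near a compact non-degenerate orbit of dimension $r$, the singular foliation defined by $F$ is symplectomorphic to the one defined by
\begin{equation*}
(I_1,\dots,I_r,q_1,\dots,q_{n-r})\quad\text{on}\quad \bigl(T^*T^r\times\R^{2n-2r}\bigr)/\Delta
\end{equation*}
near its central torus. The $I_j$ are the momenta on $T^*T^r$. The $q_j$ form elliptic blocks $x^2+y^2$, hyperbolic blocks $xy$ and focus-focus blocks $(x_1y_1+x_2y_2,\ x_1y_2-x_2y_1)$. The finite group $\Delta$ acts freely, by translations on $T^r$ and by linear symplectic maps preserving each $q_j$.

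Near any non-degenerate point the same holds with $T^r$ replaced by $\R^r$ and $\Delta$ trivial.
\end{theorem}

We shall use the following standard consequences. The points of rank $r$ form a submanifold $X_r$ of dimension $2r$. On the leaf through the centre of a model, the $\R^n$-action of $F$ is the model action up to a linear automorphism of $\R^n$. A leaf is a finite union of orbits, and the closure of each orbit contains a compact orbit. Locally a leaf is a union of isotropic coordinate subspaces. It is therefore a neighbourhood retract, and $\omega$ is exact near it.

Let $\pi:X\to\overline{\mathcal B}$ be the projection to the space of leaves, which is compact and metrizable. For a leaf $\Lambda$, the sets $\pi^{-1}(U)$ with $U\ni\Lambda$ open form a neighbourhood basis of $\Lambda$. Fix a retraction of a neighbourhood onto $\Lambda$. Given $U$, the inclusion $\pi^{-1}(U')\to\pi^{-1}(U)$ is homotopic to the retraction for all small $U'\ni\Lambda$. In particular, for leaves $\Lambda'$ near $\Lambda$ there is a \emph{specialization} homomorphism $\pi_1\Lambda'\to\pi_1\Lambda$. It is defined up to conjugation and is compatible with the maps to $\pi_1X$.

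\section{Torus Actions on Singular Leaves}
\label{Section 3}
In this section we collect the facts about periodic flows that we need. Lemmas \ref{Lemma 3.1} and \ref{Lemma 3.2} are due to Zung \cite{Z1}. We indicate their proofs to make clear that non-splitting is not used. Fix a leaf $\Lambda$ and a system $F$ defining it. An \emph{open orbit} is an orbit which is open in $\Lambda$.

\begin{lemma}
\label{Lemma 3.1}
All open orbits of $\Lambda$ have the same stabilizer $Z\subset\R^n$. Let $\mathfrak t$ be its linear span and $d=n-\dim\mathfrak t$. Then $T=\mathfrak t/Z$ is a compact torus acting on $\Lambda$. At every compact orbit, $d$ is the total number of hyperbolic and focus-focus blocks.
\end{lemma}
\begin{proof}
Let $O$ be a compact orbit and $u\in\R^n$. If $x$ is close enough to $O$, the path $(tu)\cdot x$, $0\leq t\leq1$, stays in the model. So the stabilizer of an open orbit adjacent to $O$ can be computed in the model. There it is the same for all such orbits. Its span is generated by the $I_j$, the elliptic $q_j$ and the rotations of the focus-focus blocks. Two open orbits whose closures meet are adjacent to a common compact orbit, and $\Lambda$ is connected.
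\end{proof}

If $d\leq1$, then $\Lambda/T$ is a point or a finite graph. We call $\Lambda$ a \emph{hyperbolic leaf} if it has corank one and $d=1$. We call it a \emph{saddle-saddle leaf} if it has corank two and $d=2$; then every compact orbit has two hyperbolic blocks and no other block. A leaf of corank at most two either has $d\leq1$ or is a saddle-saddle leaf.

\begin{lemma}
\label{Lemma 3.2}
Let $\Lambda$ be a hyperbolic leaf. The action of $T\cong T^{n-1}$ extends to a locally free action on a neighbourhood of $\Lambda$ which preserves every leaf. The quotient of each leaf in this neighbourhood is a finite graph. Near any hyperbolic leaf $\Lambda'$ in this neighbourhood, the actions associated with $\Lambda$ and with $\Lambda'$ have the same orbits.
\end{lemma}
\begin{proof}
Near a compact orbit, use the flows of $I_1,\dots,I_{n-1}$. Near an open orbit, the implicit function theorem continues each $z\in Z$ uniquely to a period $z(x)$, meaning that $z(x)\cdot x=x$. These periods generate a torus action, and by uniqueness the local actions agree. The orbit of a regular point is the affine subtorus whose fundamental group is the continuation of that of an open orbit $T^{n-1}\times\R$ of $\Lambda$. This description does not depend on $F$, and it gives the same subtori when we start from $\Lambda'$.
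\end{proof}

The loops $t\mapsto(tz)\cdot x$ define a homomorphism from $\pi_1T$ to the centre of $\pi_1\Lambda$. For a saddle-saddle leaf, $\pi_1T=Z\cong\Z^{n-2}$.

\begin{lemma}
\label{Lemma 3.3}
If $\Lambda$ is a saddle-saddle leaf, there is a homomorphism $\tau:\pi_1\Lambda\to\R^n$ whose composition with $Z\to\pi_1\Lambda$ is the inclusion.
\end{lemma}
\begin{proof}
In a local model, $\Lambda=\R^r\times\prod_j\{x_jy_j=0\}$. Let $e_j,v_j\in\R^n$ generate $\partial_{\theta_j}$ and $y_j\partial_{y_j}-x_j\partial_{x_j}$, where $\theta_j$ are the coordinates on $\R^r$. On the regular part of the model consider the $\R^n$-valued functions
\begin{equation*}
t=\text{const}+\sum\theta_je_j+\sum l_jv_j,\qquad
l_j=\begin{cases}-\log\lvert x_j\rvert&\text{on }y_j=0,\\ \log\lvert y_j\rvert&\text{on }x_j=0.\end{cases}
\end{equation*}
They have an intrinsic description. They satisfy $t(u\cdot x)=t(x)+u$ for small $u$. Moreover, if curves $\alpha,\beta$ leave a point of corank one along an $x_j$-branch and a $y_j$-branch respectively, then
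\begin{equation*}
t(\beta(s))-t(\alpha(s))-\log\lvert s^2\omega(\alpha'(0),\beta'(0))\rvert\,v_j\to0\quad\text{as }s\to0^+.
\end{equation*}
These two conditions determine $t$ locally up to one additive constant. So the functions $t$ form a local system of $\R^n$-torsors on $\Lambda$, and we take $\tau$ to be its monodromy.
\end{proof}

\section{Random Rhombic Tilings in Saddle-Saddle Leaves}
\label{Section 4}
Throughout this section, $\Lambda$ is a saddle-saddle leaf, $G=\pi_1\Lambda$, and $V=\R^n/\mathfrak t$ is a plane on which we fix a Euclidean metric. We shall construct actions of $G$ on locally finite trees. When $n=2$ we have $Z=0$, and the complex $\Pi$ below is just the universal cover of $\Lambda$.

\subsection{Chambers and walls}
\quad\par
By Lemma \ref{Lemma 3.3}, $Z$ is a central subgroup of $G$. The $\R^n$-action lifts to the universal cover $\tilde\Lambda$. The subspace $\mathfrak t$ acts freely there: $T$ has finite stabilizers on $\Lambda$, so an element of $\mathfrak t$ with a fixed point has a multiple in $Z$, and $Z$ acts by deck transformations. Hence
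\begin{equation*}
\Pi=\tilde\Lambda/\mathfrak t=(\tilde\Lambda/Z)/T
\end{equation*}
is simply connected and locally modelled on the product of two crosses $\{x_1y_1=0\}\times\{x_2y_2=0\}$. It has commuting actions of $G$ and $V$. We call the $V$-orbits of dimension $2$, $1$ and $0$ \emph{chambers}, \emph{edges} and \emph{nodes}. The group $V$ acts simply transitively on each chamber. Each edge is an open interval with a node at either end. The group $G$ has finitely many orbits of chambers, and the stabilizer of each chamber is $Z$.

Along an edge there are four local sheets, which we call \emph{sides} of the chambers containing them. At a node there are sixteen local quadrants, called \emph{corners}. The stabilizer of an edge is a line in $V$. The \emph{outward vector} of a side is the unit vector in this line whose flow pushes the side towards the edge. The four sides along an edge have outward vectors $v,-v,v,-v$. The two sides meeting in a corner have independent outward vectors, which span the \emph{cone} of the corner. The next lemma is a case of the description of orbits by fans in \cite{ZM}.

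\begin{lemma}
\label{Lemma 4.1}
The cones of the corners of a chamber $P$ form a complete fan in $V$, whose rays correspond to the sides of $P$.
\end{lemma}
\begin{proof}
Let $x\in P$ and $u\in V$. By the local model, $(tu)\cdot x$ converges into a given corner as $t\to+\infty$ if and only if $u$ is interior to its cone, and this does not depend on $x$. So the cones have disjoint interiors. The two ends of a side give two cones, adjacent to its ray from opposite sides. There are finitely many cones and at least one, so they cover $V$.
\end{proof}

At each node, declare the four edges of each of the two crosses to be equivalent. A \emph{wall} is the closure of the union of an equivalence class of edges. Its edges have a common stabilizer. Let $\R v_1,\dots,\R v_m$ be the distinct stabilizers which occur, with $\lvert v_i\rvert=1$. An \emph{$i$-wall} is a wall with stabilizer $\R v_i$. A side along it is \emph{negative} if its outward vector is $v_i$, and \emph{positive} otherwise.

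Since $\Pi$ is simply connected, there is an integer-valued function $h_i$ on the set of chambers with the following properties. Along an $i$-wall it is larger by one on the positive sides than on the negative sides. Along any other wall it takes the same value on all four sides. We have $h_i(gP)=h_i(P)+h_i(g)$ for a homomorphism $h_i:G\to\Z$. Put
\begin{equation*}
h=\sum_ih_iv_i .
\end{equation*}

\subsection{Apartments}
\quad\par
The cross $xy=0$ has two smoothings, $xy>0$ and $xy<0$. Each of them matches the negative sides along an edge with the positive sides. The two matchings are distinguished intrinsically, by the sign of $\omega$ on a pair of vectors pointing into the matched sides.

A \emph{sign function} $\epsilon$ assigns a sign, hence a matching, to every wall. It defines a square complex as follows. The \emph{vertices} are the chambers. Each matched pair of sides gives a $1$-cell, called a \emph{step}. At each node the sixteen corners fall into four cycles of length four, and each cycle bounds a $2$-cell. A connected component of this complex is an \emph{apartment}. We write $A(P,\epsilon)$ for the apartment containing $P$.

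Along a step leaving $P$, the function $h$ changes by the outward vector of the corresponding side of $P$. So $h$ extends affinely over the $2$-cells and maps each of them onto a rhombus. We extend the $h_i$ in the same way. This is de Bruijn's duality between arrangements of lines and rhombic tilings \cite{dB}.

\begin{lemma}
\label{Lemma 4.2}
For every apartment $A$, the map $h:A\to V$ is a homeomorphism. The stabilizer of $A$ in $G$ is abelian.
\end{lemma}
\begin{proof}
By Lemma \ref{Lemma 4.1}, the rhombi at a vertex fit around its image exactly once. So $A$ is a flat surface and $h$ is a local isometry. Only finitely many shapes of rhombi occur, so $A$ is complete and $h$ is a covering of $V$.

The stabilizer acts on $A\cong V$ by translations. A commutator in it therefore fixes a chamber and lies in $Z$. It is also killed by $\tau$, so it is trivial by Lemma \ref{Lemma 3.3}.
\end{proof}

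From now on we identify each apartment with a tiling of $V$. An \emph{$i$-ribbon} is a maximal chain of rhombi glued along steps parallel to $v_i$. These steps all cross the same wall, which we say \emph{carries} the ribbon. Each rhombus of the chain advances in $V/\R v_i$ by an amount bounded below. So the ribbon is the region between a Lipschitz graph over $V/\R v_i$ and its translate by $v_i$. We call these two curves its \emph{borders}.

\begin{lemma}
\label{Lemma 4.3}
The following hold in any apartment.
\begin{enumerate}
\item A wall carries at most one ribbon.
\item Two ribbons cross at most once.
\item A shortest path of steps crosses each ribbon at most once.
\end{enumerate}
\end{lemma}
\begin{proof}
A line in the direction $v_i$ crosses every $i$-ribbon once, and $h_i$ increases by one each time. So the $i$-ribbons are distinguished by the value of $h_i$ on their negative borders. This value depends only on the wall, which proves (1). Along an $i$-ribbon, all crossings with $j$-ribbons advance by the same vector $v_j$ or $-v_j$. So $h_j$ is monotone along it, which proves (2).

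Suppose a path crosses a ribbon and later crosses back. Replace this excursion by the arc of the border with the same ends. By (2) the arc crosses only the ribbons which separate its ends, once each. So the new path is shorter.
\end{proof}

To \emph{flip} a wall means to change the value of $\epsilon$ on it. Lemma \ref{Lemma 4.3} has the following consequence, which we use repeatedly.
\begin{quote}
$(\ast)$ If the flipped wall carries no ribbon of $A(P,\epsilon)$, this apartment does not change. Otherwise the part of it on the same side of the ribbon as $P$ does not change. This part contains an open sector of $V$.
\end{quote}

\subsection{Random apartments}
\quad\par
Choose the signs of the walls independently and uniformly. The resulting probability measure is $G$-invariant, and it is preserved by flips. Any bounded piece of any apartment occurs with positive probability, since it depends on finitely many signs.

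\begin{lemma}
\label{Lemma 4.4}
Let $\Phi(P,\epsilon)$ be measurable, with values in $\R$ or in a countable set. Suppose that, almost surely, $\Phi$ is unchanged by flipping any one wall and depends on $P$ only through $A(P,\epsilon)$. Then $\Phi$ is almost surely equal to a constant independent of $P$.
\end{lemma}
\begin{proof}
By Kolmogorov's zero-one law, $\Phi(P,\cdot)$ is almost surely constant for each $P$. If two chambers can be joined by a step, they are so joined with positive probability, so their constants agree. Any two chambers are connected by a chain of such pairs.
\end{proof}

By a \emph{local function} we mean a bounded measurable $G$-invariant function $f(A,x)$ of an apartment $A$ and a point $x\in A$ which depends only on the part of $A$ within a fixed distance of $x$.

\begin{lemma}
\label{Lemma 4.5}
For every local function $f$ there is a constant $\bar f$ such that, almost surely, for every apartment $A$,
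\begin{equation*}
f(A,Rx)\to\bar f\quad\text{weakly in }L^2_{\operatorname{loc}}(V)\text{ as }R\to\infty .
\end{equation*}
If $f\geq0$, and $f>0$ on a set of positive area in some apartment, then $\bar f>0$.
\end{lemma}
\begin{proof}
Consider the pairs $(\epsilon,x)$, where $x$ lies in the disjoint union of the apartments of $\epsilon$. Give this space the measure obtained by integrating area against the law of $\epsilon$. Translation within apartments is a measure-preserving action of $V$, and it commutes with $G/Z$. The quotient by $G/Z$ has finite measure, because $G/Z$ acts freely on chambers with finitely many orbits.

The ergodic theorem for $\R^2$-actions (in the form given in \cite[\S7.1]{JKO}) yields weak convergence to a constant $\bar f(A)$ which has the same mean as $f$. This constant can be read off from any open sector. By $(\ast)$ and Lemma \ref{Lemma 4.4}, it is deterministic.
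\end{proof}

Let $J$ be a subset of $\{1,\dots,m\}$. A \emph{$J$-wall} is an $i$-wall with $i\in J$, and similarly for ribbons. Put $h_J=\sum_{i\in J}h_i$. A \emph{$J$-slab} is a component of the complement of the $J$-walls in $\Pi$. If the $J$-walls are pairwise disjoint, then $h_J$ is constant on the negative sides of each of them. We call this value the \emph{index} of the wall and of the ribbon it carries.

\begin{proposition}
\label{Proposition 4.6}
After replacing some of the $v_i$ by $-v_i$, one can partition $\{1,\dots,m\}$ into at least two \emph{classes} $J$ so that the following hold.
\begin{enumerate}
\item Distinct walls of the same class are disjoint.
\item There are pairwise linearly independent $\delta_J\in V^*$ such that, almost surely, $h_J(x)=\delta_J(x)+o(\lvert x\rvert)$ on every apartment.
\item Almost surely, every apartment has exactly one $J$-ribbon of each index $k\in\Z$. It separates the vertices with $h_J\leq k$ from those with $h_J>k$. Any two ribbons of different classes cross.
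\item Every $J$-slab is adjacent to exactly two $J$-walls.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma \ref{Lemma 4.5} to the components of $dh_i$, and call the limit $\delta_i\in V^*$. The function $dh_i(v_i)$ equals $1$ on $i$-ribbons and $0$ elsewhere, so $\delta_i(v_i)>0$. The functions $h_i(Rx)/R$ are uniformly Lipschitz, so they converge locally uniformly to $\delta_i$. It follows that $dh_i\wedge dh_j=d(h_i\,dh_j)$ has weak limit $\delta_i\wedge\delta_j$ under rescaling. For $i\neq j$, this form is a fixed non-zero constant on rhombi spanned by $v_i,v_j$ and vanishes elsewhere. By Lemma \ref{Lemma 4.5}, some $i$-wall meets some $j$-wall if and only if $\delta_i\wedge\delta_j\neq0$.

Put $i$ and $j$ in the same class if $\delta_i\wedge\delta_j=0$. There are at least two classes because $\Pi$ has a node. Choose the signs of the $v_i$ so that the $\delta_i$ in each class are positively proportional, and let $\delta_J$ be their sum. This gives (1) and (2).

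Since $h_i$ is bounded on an $i$-ribbon, the two ends of any $J$-ribbon are asymptotic to the two directions of $\ker\delta_J$. Its positive side contains all distant points of any ray on which $\delta_J>0$, and likewise for its negative side. Hence the $J$-ribbons, being disjoint, are nested and consistently co-oriented. Since $h_J$ is unbounded in both directions, their indices run through $\Z$ in order. For $I\neq J$, the function $h_I$ goes from $-\infty$ to $+\infty$ along a $J$-ribbon. This proves (3).

A \emph{$J$-strip} is a component of what remains of an apartment when the steps and rhombi of its $J$-ribbons are removed. By (3) and Lemma \ref{Lemma 4.3}, almost surely the strips are the parts between consecutive $J$-ribbons. The chambers of a $J$-slab can be connected by steps not crossing $J$-walls. So Lemma \ref{Lemma 4.4} also holds for functions on the chambers of one $J$-slab which depend on $P$ only through its strip.

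Let $\Phi(P,\epsilon)$ be the pair of walls carrying the two ribbons which bound the strip of $P$. Flipping a $J$-wall changes neither the strip nor this pair. A ribbon of another class crosses both bounding ribbons. So after its wall is flipped, the unchanged half of the strip still borders on the same two walls. Thus $\Phi$ is constant on each slab. Every $J$-wall adjacent to the slab belongs to $\Phi(P,\epsilon)$ for some chamber $P$ of the slab. This proves (4).
\end{proof}

\begin{corollary}
\label{Corollary 4.7}
Let $\rho$ be a homomorphism from $G$ to a torsion-free group. If $\rho$ kills the stabilizer of one $J$-slab, then $\rho$ factors through a free group.
\end{corollary}
\begin{proof}
The $J$-slabs, together with disjoint regular neighbourhoods of the $J$-walls, form a cover of $\Pi$ by connected open sets. Its nerve $\mathcal T$ is a graph, and it is a tree because $\Pi$ is simply connected. A wall is adjacent to at most four slabs and a slab to two walls, so $\mathcal T$ is locally finite. Hence all vertex stabilizers are commensurable, and $\rho$ kills all of them. The quotient of $G$ by the subgroup they generate is the free group $\pi_1(\mathcal T/G)$.
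\end{proof}

\section{Fundamental Groups of Leaves}
\label{Section 5}
In this section, $\Gamma$ is a torsion-free group with a non-empty family $\mathcal P$ of subgroups such that every non-trivial element lies in exactly one member of $\mathcal P$. If $g^k$ is a non-trivial element of $C\in\mathcal P$, then $g\in C$. So, for subgroups of $\Gamma$, the properties of being trivial and of lying in $C$ depend only on the commensurability class.

\begin{proposition}
\label{Proposition 5.1}
Let $\Lambda$ be a leaf of corank at most two and $G=\pi_1\Lambda$. Suppose that $\rho:G\to\Gamma$ sends any two commuting elements into a common member of $\mathcal P$. Then either $\rho(G)$ lies in a member of $\mathcal P$, or $\rho$ factors through a free group.
\end{proposition}

As a toy model, let $\Lambda$ be a product of two graphs, so that $G=G_1\times G_2$ with $G_1,G_2$ free. If $\rho$ kills one factor, it factors through the other. If not, an element of $G_1$ with non-trivial image in $C\in\mathcal P$ forces $\rho(G_2)\subset C$, and then $\rho(G_1)\subset C$ as well. In general, periodic apartments will supply the commuting elements, and random apartments will show that there are enough of them.

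\begin{proof}
Suppose first that $d\leq1$. If $\rho$ is non-trivial on the central image of $\pi_1T$, then $\rho(G)$ lies in a member of $\mathcal P$. Otherwise $\rho$ kills the fundamental group of every $T$-orbit, as the image of $\pi_1T$ has finite index in it. The covering of $\Lambda$ defined by $\rho$ is then trivial over each orbit, so it descends to $\Lambda/T$. Thus $\rho$ factors through the free group $\pi_1(\Lambda/T)$.

Now let $\Lambda$ be a saddle-saddle leaf. We call an apartment \emph{typical} if it has the almost sure properties of Section \ref{Section 4}. Fix a chamber $P$ and normalize $h_i(P)=0$ for all $i$.

\emph{Step 1: periodic apartments.} Let $s=(s_J)$ be a family of sequences $s_J:\Z\to\{\pm\}$, one for each class. Give every $J$-wall of index $k$ the sign $s_J(k)$, and let $A(s)$ be the resulting apartment through $P$. By Proposition \ref{Proposition 4.6}(3), every typical apartment through $P$ has this form.

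Fix one typical apartment $A(s^0)$. Take a disc around $P$ in it which contains a crossing of ribbons for every pair of classes. Choose $M$ so that the ribbons meeting this disc have indices in $[-M,M]$. Let $\mathcal S_J$ be the set of periodic sequences which agree with $s_J^0$ on $[-M,M]$, and let $\mathcal S=\prod_J\mathcal S_J$.

For $s\in\mathcal S$, the sign function is invariant under a subgroup of finite index in $G$. So the stabilizer $G(s)$ of $A(s)$ acts on $A(s)$ as a lattice of translations, and every ribbon is periodic. The $J$-ribbons are disjoint, so they have a common direction. Since $A(s)$ contains the chosen disc, it contains a crossing for every pair of classes. By Lemma \ref{Lemma 4.3}(2), the directions of different classes are different. Let $G_J(s)\subset G(s)$ be the stabilizer of the $J$-strip through $P$. It acts cocompactly on this strip. We have:
\begin{enumerate}
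\item[(i)] $G_I(s)G_J(s)$ has finite index in $G(s)$ for $I\neq J$;
\item[(ii)] if $s$ and $s'$ differ only in the coordinate $J$, then $G_J(s)$ and $G_J(s')$ are commensurable.
\end{enumerate}
For (ii), note that $A(s)$ and $A(s')$ have the same $J$-strip through $P$, and both groups have finite index in its stabilizer.

\emph{Step 2: a dichotomy.} We claim that one of the following holds.
\begin{enumerate}
\item[(A)] There is $C\in\mathcal P$ with $\rho(G(s))\subset C$ for all $s\in\mathcal S$.
\item[(B)] There is a class $J$ with $\rho(G_J(s))=1$ for all $s\in\mathcal S$.
\end{enumerate}
By Lemma \ref{Lemma 4.2}, $G(s)$ is abelian. So if $\rho(G(s))\neq1$, it lies in a unique member of $\mathcal P$, which we call the \emph{colour} of $s$. Say that $J$ is \emph{free} at $s$ if $\rho(G_J(s))\neq1$. By (ii), changing a free coordinate preserves the colour. By (i), at most one coordinate is not free at a coloured point.

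If (A) fails, choose coloured points $s,s'$ of different colours which differ in as few coordinates as possible. They cannot differ in a coordinate which is free at either of them. So they differ in exactly one coordinate $J$, which is free at neither, and all other coordinates are free at both. Changing one of the other coordinates in the same way in $s$ and $s'$ gives another such pair. By repeating this, and then using (ii), we see that $J$ is nowhere free. This is (B).

\emph{Step 3: closing up.} Let $A$ be typical. Call $g\in G$ \emph{marked} for $A$ if $gP\in A$ and, for all classes $J$,
\begin{equation}
\label{Equation 5.1}
\text{the $J$-ribbon of $A$ of index } h_J(g)+k \text{ has sign } s_J^0(k)\quad\text{for }\lvert k\rvert\leq M .
\end{equation}
Suppose that $g,g'$ are marked, and that $\gamma=g^{-1}g'$ satisfies $\lvert h_J(\gamma)\rvert>2M$ for all $J$. We claim that $\gamma\in G(s')$ for some $s'\in\mathcal S$.

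Write $g^{-1}A=A(s)$. Let $s_J'$ be the sequence of period $\lvert h_J(\gamma)\rvert$ which agrees with $s_J$ between $0$ and $h_J(\gamma)$. It exists and lies in $\mathcal S_J$ because $g$ and $g'$ are both marked. By Lemma \ref{Lemma 4.3}(3), a shortest path from $P$ to $\gamma P$ in $A(s)$ crosses only ribbons with indices in these intervals. So the same path lies in $A(s')$. The sign function of $s'$ is $\gamma$-invariant, and the claim follows.

\emph{Step 4: case (A).} Let $H=\rho^{-1}(C)$. Take a disc $D$ around $P$ in $A(s^0)$ which contains a step of every ribbon of index in $[-M,M]$. If $gD\subset A$, then $g$ is marked. So by Lemma \ref{Lemma 4.5}, almost surely every open sector of every apartment contains arbitrarily distant vertices $gP$ with $g$ marked.

Given two marked elements, choose a third one far away in a sector which avoids all the lines $\ker\delta_J$. Step 3 shows that the three lie in the same left coset of $H$. Thus the marked elements of $A(Q,\epsilon)$ determine a single coset $\Phi(Q,\epsilon)\in G/H$. By $(\ast)$, it is unchanged by a flip. By Lemma \ref{Lemma 4.4}, $\Phi$ is constant. But $\Phi$ is $G$-equivariant, so $G$ fixes a point of $G/H$. Hence $\rho(G)\subset C$.

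\emph{Step 5: case (B).} Let $\Sigma$ be the $J$-slab containing $P$, with stabilizer $G_\Sigma$. Consider a $J$-strip in $\Sigma$ of a typical apartment. Call $g\in G_\Sigma$ \emph{marked} for the strip if $gP$ lies in it and (\ref{Equation 5.1}) holds for all classes other than $J$. This depends only on the strip, since every ribbon of another class crosses it.

For $I\neq J$, the function $\lvert h_I\rvert$ tends to infinity along the strip. So Step 3 applies to two marked elements $g,g'$ which are far apart, with $s_J'\in\mathcal S_J$ chosen arbitrarily. Indeed $h_J(\gamma)=0$, and the shortest path crosses no $J$-ribbon. We get $g^{-1}g'\in G_J(s')$, and therefore $\rho(g)=\rho(g')$.

We next show that almost surely every strip in $\Sigma$ has marked elements arbitrarily far in both directions. Order the vertices of each strip by a fixed generic linear form on $V$. By Proposition \ref{Proposition 4.6}(2), the order has the type of $\Z$. Passing to the next vertex is a measure-preserving bijection of $\{(\epsilon,Q):Q\subset\Sigma\}/G_\Sigma$, which has finite measure. By Poincar\'e recurrence, a strip with one marked element almost surely has marked elements arbitrarily far in both directions. A flip preserves at least one end of the strip, together with the marked elements far out in that end. So the existence of a marked element is unchanged by flips. It has positive probability for the strip through $P$. By the version of Lemma \ref{Lemma 4.4} for slabs, it has probability one throughout $\Sigma$.

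Consequently the marked elements of the strip through $Q$ have a common image $\Phi(Q,\epsilon)\in\rho(G)$, which is unchanged by flips. Again $\Phi$ is constant. It is also $G_\Sigma$-equivariant, so $\rho(G_\Sigma)=1$. Corollary \ref{Corollary 4.7} completes the proof.
\end{proof}

\section{Obstructions to Real Polarizations}
\label{Section 6}
We now prove the main theorems. Assume the hypotheses of Theorem \ref{Theorem 1.3}. Let $\mathcal P$ consist of the maximal cyclic subgroups of $\Gamma$ in case (a), and of the maximal abelian subgroups in case (b). In both cases Proposition \ref{Proposition 5.1} applies to every leaf of corank at most two.

\subsection{Reduction to a two-dimensional family of leaves}
\quad\par

\begin{lemma}
\label{Lemma 6.1}
There is a compact set $\mathcal B\subset\overline{\mathcal B}$ of covering dimension at most two such that
\begin{enumerate}
\item all leaves in $\mathcal B$ have corank at most two, and only finitely many have corank two;
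\item $[\omega]^{n-2}$ vanishes on $X\setminus\pi^{-1}(\mathcal B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $X$ by finitely many sets $U_a$, with systems $F_a$ as in Definition \ref{Definition 2.1}, on which $\omega$ is exact. Composing the $F_a$ with cut-off functions, we obtain a smooth map $\psi=(\psi_a):X\to\R^N$ which is constant on leaves, with $\operatorname{supp}\psi_a\subset U_a$ and $\max_a\psi_a\geq1$ everywhere. We may assume $N\geq n$. The preimage of any set of diameter less than $1$ lies in some $U_a$.

Take a cubical grid in $\R^N$ whose cubes have diameter less than $1/2$. Let $S$ be the union of its faces of codimension $n-2$, and put $\mathcal B=\pi(\psi^{-1}S)$. For $n=2$ this is all of $\overline{\mathcal B}$.

The complement of $S$ is covered by the open stars, in the barycentric subdivision, of the centres of the faces of codimension $0,\dots,n-3$. Stars belonging to the same codimension are disjoint. So $X\setminus\psi^{-1}S$ is a union of $n-2$ open sets on each of which $\omega$ is exact. This gives (2).

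By Sard's theorem we can translate the grid so that each $\psi|_{X_r}$ is transversal to the affine spans of the faces in $S$. The preimage of such a subspace is a submanifold of $X_r$ of dimension $2r-n+2$, and it is a union of orbits of dimension $r$. It is therefore empty for $r<n-2$. For $r=n-2$ it is then compact, and consists of finitely many orbits. This gives (1).

Finally, $F_a$ has rank at most two on these submanifolds and is constant along the orbits. So $F_a(U_a\cap\psi^{-1}S)$ has dimension at most two. The map from the leaf space of $U_a$ induced by $F_a$ is proper with finite fibres, and such a map does not lower dimension. Hence $\dim\mathcal B\leq2$.
\end{proof}

\subsection{Compatible quotients of fundamental groups}
\quad\par

\begin{lemma}
\label{Lemma 6.2}
There are an open set $\mathcal O\subset\mathcal B$ and normal subgroups $R(\Lambda)\subset\pi_1\Lambda$, for $\Lambda\in\mathcal B$, such that
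\begin{enumerate}
\item $\rho$ kills $R(\Lambda)$;
\item $\pi_1\Lambda/R(\Lambda)$ is free for $\Lambda\in\mathcal O$, and embeds in a member of $\mathcal P$ for $\Lambda\notin\mathcal O$;
\item specialization sends $R(\Lambda')$ into $R(\Lambda)$ for all $\Lambda'\in\mathcal B$ sufficiently near $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $\Lambda\in\mathcal B$ \emph{active} if $\rho(\pi_1\Lambda)$ lies in no member of $\mathcal P$. By specialization, the set $\mathcal A$ of active leaves is closed. A leaf with $d=0$ is a torus and is not active.

Let $\Lambda_1,\dots,\Lambda_k$ be the active leaves of corank two. By Proposition \ref{Proposition 5.1}, the restriction of $\rho$ to $\pi_1\Lambda_j$ factors through a free group $\mathbb F_j$. Choose small disjoint compact neighbourhoods $D_j$ of $\Lambda_j$ in $\mathcal B$. For $\Lambda\in D_j$ put
\begin{equation*}
R_j(\Lambda)=\ker(\pi_1\Lambda\to\pi_1\Lambda_j\to\mathbb F_j).
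\end{equation*}
These subgroups satisfy (1) and (3) on $D_j$, and the quotients are free.

The compact set $\mathcal A'=\mathcal A\setminus\bigcup_j\operatorname{int}D_j$ consists of hyperbolic leaves. By Lemma \ref{Lemma 3.2}, the germs of foliations by $T$-orbits along these leaves agree locally. Since $\mathcal A'$ is compact, they extend to one foliation over an open neighbourhood $W$ of $\mathcal A'$ in $\mathcal B$. For $\Lambda\in W$, let $R_0(\Lambda)$ be the normal subgroup generated by the fundamental groups of the $T$-orbits. The quotient is the free group $\pi_1(\Lambda/T)$, and (3) holds on $W$.

If $\Lambda\in\mathcal A'$, then $\rho$ kills $R_0(\Lambda)$, by the first paragraph of the proof of Proposition \ref{Proposition 5.1}. If moreover $\Lambda\in D_j$, then the image of $\pi_1\Lambda$ in $\mathbb F_j$ is not cyclic, so it has trivial centre. Hence $\pi_1T$ maps trivially to $\mathbb F_j$, and $R_0(\Lambda)\subset R_j(\Lambda)$. Both properties persist for nearby leaves. After shrinking $W$, we may assume that $\rho$ kills $R_0$ on $W$ and that $R_0\subset R_j$ on $W\cap D_j$.

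Put $\mathcal O=W\cup\bigcup_j\operatorname{int}D_j$, which contains $\mathcal A$, and define
\begin{equation*}
R(\Lambda)=\begin{cases}
R_0(\Lambda)&\text{if }\Lambda\in\mathcal O\setminus\bigcup_jD_j,\\
R_j(\Lambda)&\text{if }\Lambda\in\mathcal O\cap D_j,\\
\ker(\pi_1\Lambda\to\Gamma)&\text{if }\Lambda\notin\mathcal O.
\end{cases}
\end{equation*}
Then (1) and (2) hold. The first region is open, and so is the union of the first two. Together with the inclusions $R_0\subset R_j\subset\ker\rho$, this gives (3).
\end{proof}

\subsection{Proofs of the main theorems}
\quad\par

\begin{theorem}
\label{Theorem 6.3}
($=$ Theorem \ref{Theorem 1.3}) Under hypothesis \emph{(a)} or \emph{(b)}, $\int_X\rho^*c\smile[\omega]^{n-2}=0$.
\end{theorem}
\begin{proof}
We shall show that $\rho^*c$ vanishes in the \v{C}ech cohomology of the compact set $\pi^{-1}(\mathcal B)$, hence on an open neighbourhood of it. This neighbourhood and $X\setminus\pi^{-1}(\mathcal B)$ cover $X$, so the theorem then follows from Lemma \ref{Lemma 6.1}(2).

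For an open set $U\subset\overline{\mathcal B}$, let $\mathcal G(U)$ be the fundamental groupoid of $\pi^{-1}(U)$ modulo the normal subgroupoid generated by all $R(\Lambda)$ with $\Lambda\in U\cap\mathcal B$. There are maps of complexes of presheaves
\begin{equation*}
C_b^*(\mathcal G(U),\R)\to C^*(\mathcal G(U),\R)\to C^*_{\operatorname{sing}}(\pi^{-1}(U),\R),
\end{equation*}
where $C_b^*$ denotes bounded cochains. Sheafify them and restrict to $\mathcal B$, obtaining $\mathcal C_b\to\mathcal C\to(R\pi_*\R)|_{\mathcal B}$. By proper base change, the hypercohomology of the last complex is the \v{C}ech cohomology of $\pi^{-1}(\mathcal B)$.

By Lemma \ref{Lemma 6.2}(1), $\rho$ factors through $\mathcal G(\overline{\mathcal B})$. So the restriction of $\rho^*c$ is the image of a class $\tilde c\in\mathbb H^4(\mathcal B,\mathcal C)$. In case (b), $\tilde c$ comes from $\mathbb H^4(\mathcal B,\mathcal C_b)$. It suffices to prove that $\tilde c=0$.

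We compute the stalks at $\Lambda\in\mathcal B$. Put $Q_\Lambda=\pi_1\Lambda/R(\Lambda)$. For small $U\ni\Lambda$, the inclusion of $\Lambda$ and the retraction onto it induce functors $Q_\Lambda\to\mathcal G(U)\to Q_\Lambda$ whose composition is the identity. The second functor exists by Lemma \ref{Lemma 6.2}(3). For $U'\subset U$ small enough, the functor $\mathcal G(U')\to\mathcal G(U)$ is naturally isomorphic to the composition through $Q_\Lambda$. Therefore
\begin{equation*}
\mathcal H^q(\mathcal C)_\Lambda=H^q(Q_\Lambda,\R),\qquad\mathcal H^q(\mathcal C_b)_\Lambda=H_b^q(Q_\Lambda,\R).
\end{equation*}

In case (a), every $Q_\Lambda$ is free, so $\mathcal H^q(\mathcal C)=0$ for $q\geq2$. As $\dim\mathcal B\leq2$, the hypercohomology spectral sequence gives $\mathbb H^4(\mathcal B,\mathcal C)=0$.

In case (b), put $E=\mathcal B\setminus\mathcal O$ and consider the exact sequence
\begin{equation*}
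\mathbb H_c^4(\mathcal O,\mathcal C)\to\mathbb H^4(\mathcal B,\mathcal C)\to\mathbb H^4(E,\mathcal C).
\end{equation*}
The first group vanishes as in case (a). For $\Lambda\in E$ the group $Q_\Lambda$ is abelian, so its bounded cohomology vanishes in positive degrees \cite{G}. Hence $\mathbb H^4(E,\mathcal C_b)=H^4(E,\R)=0$. Thus $\tilde c$ restricts to zero on $E$, and so $\tilde c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem 1.1}]
We may assume that $X$ is connected. Suppose that a polarization exists. In both cases $X$ is aspherical and $\Gamma=\pi_1X$ is torsion-free. Take $\rho=\operatorname{id}$ and $c=[\omega]^2$, so that the left side of (\ref{Equation 1.1}) is $\int_X\omega^n\neq0$.

In case (1), the centralizer of every non-trivial element is cyclic by Preissmann's theorem, so (a) holds. In case (2), irreducibility implies that $\Gamma$ projects injectively to a factor $\operatorname{PSL}_2(\R)$, in which non-trivial elements have abelian centralizers. The class $[\omega]$ is bounded because hyperbolic triangles have bounded area. So $c$ is bounded and (b) holds. In either case Theorem \ref{Theorem 6.3} gives a contradiction.
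\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem 1.2}]
Suppose that a polarization exists and that $\omega(u,v)\neq0$ for all independent $u,v\in\Gamma=\Z^{2n}$. Two commuting elements of $\pi_1\Lambda$ define a map $T^2\to\Lambda$. Since $[\omega]$ vanishes on $\Lambda$, their images $u,v\in\Gamma$ satisfy $\omega(u,v)=0$, so they lie in a cyclic subgroup. Hence (a) holds for $\rho=\operatorname{id}$, and $c=[\omega]^2$ contradicts Theorem \ref{Theorem 6.3}.

The forms which vanish on some independent pair of lattice vectors lie in countably many hyperplanes. When $n=2$, such a pair spans a Lagrangian subtorus, whose cosets form a linear Lagrangian fibration.
\end{proof}

We end with an application in dimension four which does not involve curvature. Oriented surface bundles over closed oriented surfaces, with fibre of genus at least two, are symplectic by Thurston's construction. Kent and Leininger \cite{KeL} found examples which satisfy the hypothesis below.

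\begin{corollary}
Let $X$ be a surface bundle over a surface, with closed oriented fibre and base of genus at least two, such that $\pi_1X$ contains no $\Z^2$. Then no symplectic form on $X$ has a real polarization with compact leaves and non-degenerate singularities.
\end{corollary}
\begin{proof}
The centralizer of a non-trivial element of the fibre group lies in the fibre group. The centralizer of any other non-trivial element injects into a centralizer in the base group. So all these centralizers are cyclic, and we conclude as in Theorem \ref{Theorem 1.1}(1).
\end{proof}

\appendix
\section{Degenerate Leaves in Dimension Four}
\label{Appendix A}
Some degenerate singularities, such as parabolic orbits, persist under integrable perturbations. The basic example of a leaf containing one is a cuspidal torus, the product of a circle and a closed curve with a cusp. Such leaves do not affect our results in dimension four.

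\begin{proposition}
Let $n=2$, and allow finitely many leaves in Definition \ref{Definition 2.1} to contain degenerate points. Suppose that each of these leaves is homeomorphic to a finite polyhedron and has a torus action whose orbit space is a point or a finite graph. Then Theorems \ref{Theorem 1.1}, \ref{Theorem 1.2} and \ref{Theorem 1.3} remain true.
\end{proposition}
\begin{proof}
The degenerate leaves are neighbourhood retracts, and the first paragraph of the proof of Proposition \ref{Proposition 5.1} applies to them. Take $\mathcal B=\overline{\mathcal B}$. Locally it maps properly to $\R^2$ with totally disconnected fibres, so it has dimension at most two.

In Lemma \ref{Lemma 6.2}, first choose neighbourhoods $D_j$ of the active degenerate leaves. The non-degenerate leaves of corank two are countable and can accumulate only at degenerate leaves. So we may assume that none of them lies on $\partial D_j$, and only finitely many active ones lie outside these $D_j$. We treat those as before, and the proof of Theorem \ref{Theorem 6.3} is unchanged.

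For Theorem \ref{Theorem 1.2} we also need $[\omega]$ to vanish on a degenerate leaf $\Lambda$, or at least the conclusion of Proposition \ref{Proposition 5.1} for it. Suppose that $\omega$ vanishes on no independent pair of lattice vectors, and that this conclusion fails. Then the image of $\pi_1\Lambda$ in $\Z^4$ is not cyclic, and some central element has non-zero image. So there is a map $T^2\to\Lambda$ on which $[\omega]$ is non-zero. This is impossible if $[\omega]|_\Lambda=0$, which holds whenever $\Lambda$ is triangulated by smooth isotropic simplices, as a cuspidal torus is. Accordingly, the assertion about Theorem \ref{Theorem 1.2} is made only for degenerate leaves which are isotropic in the sense that $[\omega]|_\Lambda=0$.
\end{proof}

Some restriction on the singularities is necessary, by the construction in \cite{F}. Our method does not decide whether the manifolds in Theorems \ref{Theorem 1.1} and \ref{Theorem 1.2} carry real-analytic integrable systems with arbitrary singularities.

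\end{document}
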